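\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gt}{\mathrm G_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Un}{\mathrm U}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\un}{\mathfrak u}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Weak holonomy $\Gt$ in cohomogeneity one]{Infinitely many
cohomogeneity-one manifolds with weak holonomy $\Gt$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C25; secondary 53C29, 57S15}
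\keywords{Weak holonomy, nearly parallel, cohomogeneity-one, Spin(7) cone}

\begin{abstract}
Weak holonomy $\Gt$-structures with a cohomogeneity-one action of
$\SU(2)\times\SU(2)\times\Un(1)$ are constructed. They depend on two small
parameters, which describe the special orbits. Rational values give compact,
simply-connected Einstein manifolds whose cones have holonomy $\Spin(7)$.
These are neither homogeneous nor obtained by squashing a 3-Sasakian metric,
and they realise infinitely many homotopy types. The proof replaces the special
orbits of the squashed seven-sphere by twisted families of Eguchi--Hanson
spaces.
\end{abstract}
\maketitle

\section{Introduction}

A $\Gt$-structure on a seven-manifold $M$ is a three-form $\phi$ modelled at
each point on the cross product of $\mathbb R^7$. It has \emph{weak holonomy}
$\Gt$, in the sense of Gray \cite{Gray}, if $d\phi=\lambda{*\phi}$ for a
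constant $\lambda\ne0$; such structures are also called nearly parallel. The
associated metric is Einstein, and the cone over it has holonomy contained in
$\Spin(7)$ \cite{Baer}. When $M$ is compact and simply-connected and the
holonomy is all of $\Spin(7)$, the structure is called \emph{proper}.

There are two classical sources of proper structures. The homogeneous ones were
classified by Friedrich, Kath, Moroianu \& Semmelmann \cite{FKMS}. The others
come from shrinking the leaves of the canonical foliation of a 3-Sasakian
manifold \cite{FKMS,GS}, and we refer to these as \emph{squashed}. Some squashed
examples have cohomogeneity one \cite{BGM,GWZ}.

The search for further examples of cohomogeneity one began with Cleyton \&
Swann \cite{CS}. They listed the possible principal orbits, reduced the
equations to ordinary differential equations, and compared the local solutions
with the boundary conditions at special orbits. They treated simple symmetry
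groups, where the only complete solutions have constant curvature. For the
principal orbit $S^3\times S^3$ the groups are not simple. This case has been
studied by Podest\`a \cite{Podesta} and Singhal \cite{Singhal}, and Salamon \&
Singhal \cite{SS} have recently obtained a new inhomogeneous structure on the
Berger space. Incomplete examples with symmetry $T^3\times\SU(2)$ are due to
Russo \& Swann \cite{RS}. As far as we know, it has remained open whether there
are infinitely many proper structures of cohomogeneity one that are neither
homogeneous nor squashed.

In this paper we show that there are. For all sufficiently small rational
numbers $\eps_0<0$ and $\eps_1\leqslant0$, subject to a parity condition when
$\eps_1=0$, we construct a proper structure on a manifold $M(\eps_0,\eps_1)$.
Its isometry algebra is exactly $2\su(2)\oplus\un(1)$ and its principal orbits
are finite quotients of $S^3\times S^3$. If $\eps_0=-m/n$ and $\eps_1=0$, the
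manifold is a circle quotient of $S^3\times S^5$ with $H^4=\mathbb Z/n^2$. If
$\eps_1\ne0$, it is a bundle of lens spaces over $S^2\times S^2$. The precise
statement is Theorem~\ref{thm:main}.

We follow the scheme of \cite{CS}, in which one system of equations serves for
many manifolds and the topology enters only through the boundary conditions.
Our starting point is the squashed seven-sphere. It has two special orbits
$S^3$, and we replace one or both by an orbit of dimension five. Near the new
orbit the geometry is a family of small Eguchi--Hanson spaces over $S^3$. The
equations force the circle that collapses there to be tilted, with a slope
proportional to the area of the exceptional sphere. We treat this slope as a
real parameter and obtain estimates that are uniform as it tends to zero. The
rigidity of the squashed sphere, proved by Alexandrov \& Semmelmann \cite{AS},
then allows the two ends to be matched.

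Several ideas are borrowed. Selecting compact manifolds from a continuous family
of local solutions by a rationality condition is the method of Gauntlett et
al.\ \cite{GMSW} in Sasaki--Einstein geometry. The five-dimensional special
orbits are those used by Foscolo, Haskins \& Nordstr\"om \cite{FHN} for holonomy
$\Gt$. Matching two families of smoothly closing solutions is the strategy of
Foscolo \& Haskins \cite{FH} for nearly K\"ahler manifolds. Resolutions by
families of Eguchi--Hanson spaces were studied by Joyce \& Karigiannis
\cite{JK} in the torsion-free case.

\section{$\Gt$-Structures}\label{sec:G2}

Let $dt,v_1,\dots,v_6$ be an orthonormal coframe. We often omit wedge signs and
write $v_{12}=v_1v_2=v_1\wedge v_2$. For an angle $\theta$, put
\begin{equation}\label{eq:su3}
 \omega=v_{12}+v_{34}+v_{56},\qquad
 \Omega=e^{i\theta}(v_1+iv_2)(v_3+iv_4)(v_5+iv_6).
\end{equation}
Then $\phi=dt\wedge\omega+\re\Omega$ is a $\Gt$-structure, and
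$*\phi=\frac12\omega^2-dt\wedge\im\Omega$. Suppose that $(\omega,\Omega)$ is a
family of such forms on a six-manifold, and let a prime denote $d/dt$. The
structure has weak holonomy $\Gt$ exactly when
\begin{gather}
 d\re\Omega=\tfrac12\lambda\omega^2,\label{eq:con}\\
 \re\Omega'=d\omega-\lambda\im\Omega,\qquad
 (\tfrac12\omega^2)'=-d\im\Omega,\label{eq:evo}
\end{gather}
where $d$ acts on the six-manifold; see \cite{FIMU,Stock}. The last equation is
a consequence of the other two, but it will be useful to keep it. We fix the
scale by $\lambda=12/\sqrt5$, and we put $b_*=1/(2\sqrt5)$.

We need three facts from \cite{FKMS}. Every Killing field of a proper structure
preserves $\phi$. A homogeneous proper structure lives on $S^7$, on the Berger
space $\SO(5)/\SO(3)$ or on an Aloff--Wallach space $\SU(3)/\Un(1)$. Finally,
a squashed metric has an algebra $\su(2)$ of Killing fields of constant length,
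namely the Reeb fields. The squashing of the round $S^7$ is proper, and we write
$\phi_*$ for its three-form.

Alexandrov \& Semmelmann \cite{AS} call a three-form an infinitesimal
deformation if it solves the linearisation of $d\phi=\lambda{*\phi}$ and the
induced variation of the metric is a trace-free, divergence-free solution of the
linearised Einstein equation. They prove that $\phi_*$ has no non-zero
infinitesimal deformation.

Suppose that a three-form $\dot\phi$ on $S^7$ is, near each point, the
derivative of a family of solutions through $\phi_*$ with $\lambda$ fixed. The
induced variation $\dot g$ solves the linearised Einstein equation with fixed
constant. Integrating the linearised scalar curvature shows that $\dot g$
preserves the volume. By the theorem of Berger \& Ebin
\cite[Chapter~12]{Besse}, subtracting a Lie derivative makes $\dot g$ trace-free
and divergence-free. So the result of \cite{AS} takes the following form.

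\begin{proposition}\label{prop:rigid}
Any such $\dot\phi$ is equal to $L_X\phi_*$ for some vector field $X$ on
$S^7$.\qed
\end{proposition}

\section{Principal Orbit Structure}\label{sec:orbit}

Let $G=\SU(2)\times\SU(2)$. Choose left-invariant coframes $e_i$ and $f_i$ on
the two factors with $de_i=-e_{jk}$ and $df_i=-f_{jk}$, for $(ijk)$ cyclic. Let
$E_i$ and $F_i$ be the dual fields. The fields $E_3$ and $F_3$ generate a maximal
torus $T=\{(z_1,z_2)\}$, acting on the right, and $\exp(\vartheta E_3)$ is
$(e^{i\vartheta/2},1)$. Put
\[
 \mu=e_1f_1+e_2f_2,\qquad \kappa=e_1f_2+f_1e_2,\qquad \nu=e_3-f_3 .
\]
Then
\begin{equation}\label{eq:str}
 d\mu=-\nu\kappa,\qquad d\kappa=\nu\mu,\qquad \mu^2=\kappa^2=-2e_{12}f_{12}.
\end{equation}
Apart from these squares and $e_{12}f_{12}$, all products of two of the forms
$e_{12},f_{12},\mu,\kappa$ vanish. The torus fixes $e_3$, $f_3$, $e_{12}$ and
$f_{12}$, and it multiplies $\mu+i\kappa$ by the character
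\[
 \chi(z_1,z_2)=(z_1/z_2)^2 .
\]
Forms built from these six are therefore invariant under $G$ on the left and
under $\ker\chi$ on the right. The diagonal circle in $\ker\chi$ supplies the
extra $\Un(1)$-symmetry.

It will be convenient to replace $f_3$ by
\[
 h=f_3-\eps e_3,
\]
where $\eps$ is a real number that we are free to choose. With $\sigma=1-\eps$
we have $dh=\eps e_{12}-f_{12}$ and $\nu=\sigma e_3-h$.

Consider the pairs $(\omega,\Omega)$ given by \eqref{eq:su3} with
\begin{equation}\label{eq:frame}
\begin{aligned}
 v_1&=a(e_1-\alpha f_1),& v_3&=a(e_2-\alpha f_2),& v_5&=c(e_3-\beta h),\\
 v_2&=bf_1,& v_4&=bf_2,& v_6&=\ell h,
\end{aligned}
\end{equation}
where $a,b,c,\ell>0$. Introduce the complex numbers
\[
 u_1=a,\quad u_2=-a\alpha+ib,\quad u_3=e^{i\theta}c,\quad
 u_4=e^{i\theta}(-c\beta+i\ell).
\]
Then $\Omega=(u_1e_1+u_2f_1)(u_1e_2+u_2f_2)(u_3e_3+u_4h)$, and
\begin{gather*}
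 \omega=w_1\mu+w_2e_3h,\qquad
 w_1=\im(\bar u_1u_2)=ab,\quad w_2=\im(\bar u_3u_4)=c\ell,\\
 \Omega=e_3(Pe_{12}+Bf_{12}+C\kappa)+h(Ae_{12}+Qf_{12}+D\kappa),
\end{gather*}
with
\[
 (P,B,C)=u_3(u_1^2,u_2^2,u_1u_2),\qquad (A,Q,D)=u_4(u_1^2,u_2^2,u_1u_2).
\]
Any four complex numbers with $w_1,w_2>0$ give such a pair, because multiplying
$(u_1,u_2)$ by $e^{i\vartheta}$ and $(u_3,u_4)$ by $e^{-2i\vartheta}$ does not
change $(\omega,\Omega)$. These pairs thus form a seven-manifold $\PP$ that does
not depend on $\eps$. Each choice of $\eps$ gives coordinates
$(a,b,c,\ell,\alpha,\beta,\theta)$ on it.

Let $\iota$ interchange the factors of $G$. For $\eps=0$, the substitution
$(u_1,u_2,u_3,u_4)\mapsto(\bar u_2,\bar u_1,\bar u_4,\bar u_3)$ defines an
involution $j$ of $\PP$. It sends $(\omega,\re\Omega)$ to
$(-\iota^*\omega,\iota^*\re\Omega)$. Pulling $\phi$ back by $\iota$ and
$t\mapsto-t$ shows that $j$ takes solutions of
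\eqref{eq:con}--\eqref{eq:evo} to solutions, with the direction of $t$ reversed.

\section{The Equations}

Using \eqref{eq:str}, equation \eqref{eq:con} becomes
\begin{equation}\label{eq:con2}
 \re(A+B-\eps Q)=\lambda w_1^2,\qquad \re(C+\sigma D)=\lambda w_1w_2 .
\end{equation}
Since $d\omega=-w_1\nu\kappa+w_2(e_3f_{12}-(h+\eps e_3)e_{12})$, the equations
\eqref{eq:evo} read
\begin{equation}\label{eq:evo1}
\begin{aligned}
 \re P'&=-\eps w_2-\lambda\im P,&\qquad \re A'&=-w_2-\lambda\im A,\\
 \re B'&=w_2-\lambda\im B,& \re Q'&=-\lambda\im Q,\\
 \re C'&=-\sigma w_1-\lambda\im C,& \re D'&=w_1-\lambda\im D,
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:evo2}
 (w_1^2)'=-\im(A+B-\eps Q),\qquad (w_1w_2)'=-\im(C+\sigma D).
\end{equation}
These imply that the difference of the two sides of each equation in
\eqref{eq:con2} is constant.

Let $\CC\subset\PP$ be the set where \eqref{eq:con2} holds. At a point of $\CC$,
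scaling $(u_1,u_2)$ changes the two differences at the rates
$(-2\lambda w_1^2,0)$. Scaling $(u_3,u_4)$ changes them at the rates
$(\lambda w_1^2,-\lambda w_1w_2)$. So $\CC$ is a submanifold of dimension five.

We now solve \eqref{eq:evo1} and \eqref{eq:evo2} for the derivatives of the
coordinates. In the coframe \eqref{eq:frame},
\[
 d\omega=\sum_{k=1}^2\bigl(x_kv_{13}+y_kv_{24}+z_k(v_{14}+v_{23})\bigr)v_{4+k},
\]
where
\begin{align*}
 x_1&=-\frac{\eps\ell}{a^2},&
 x_2&=-\frac{c(1+\eps\beta)}{a^2},\\
 y_1&=\frac{\ell(1-\eps\alpha^2)}{b^2}-\frac{2\sigma\alpha a}{bc},&
 y_2&=\frac{c(\beta-\alpha^2(1+\eps\beta))}{b^2}
      +\frac{2\alpha a(1-\sigma\beta)}{b\ell},\\
 z_1&=-\frac\sigma c-\frac{\eps\alpha\ell}{ab},&
 z_2&=\frac{1-\sigma\beta}{\ell}-\frac{\alpha c(1+\eps\beta)}{ab}.
\end{align*}
Put $Z=(v_1+iv_2)(v_3+iv_4)$, $\Xi=v_{13}+v_{24}$ and $\zeta=v_5+iv_6$. Then
$d\omega=\re(k_1Z\zeta+k_2Z\bar\zeta+k_3\Xi\zeta)$ with
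\begin{align*}
 2k_1&=\tfrac12(x_1-y_1)-z_2-i\bigl(\tfrac12(x_2-y_2)+z_1\bigr),\\
 2k_2&=\tfrac12(x_1-y_1)+z_2+i\bigl(\tfrac12(x_2-y_2)-z_1\bigr),\\
 2k_3&=x_1+y_1-i(x_2+y_2).
\end{align*}
Write $\hat a=a'/a$, and similarly for $b$, $c$ and $\ell$. Set
$r_1=a\alpha'/b$ and $r_2=c\beta'/\ell$. We differentiate
$\Omega=e^{i\theta}Z\zeta$ and compare the coefficients of $Z\zeta$,
$Z\bar\zeta$ and $\Xi\zeta$. This shows that \eqref{eq:evo1} is equivalent to
\begin{equation}\label{eq:cx}
\begin{gathered}
 \hat a+\hat b+\tfrac12(\hat c+\hat\ell)
   +i(\theta'+r_1+\tfrac12r_2-\lambda)=e^{-i\theta}k_1,\\
 \hat c-\hat\ell-ir_2=2e^{-i\theta}k_2,\qquad
 \hat a-\hat b-ir_1=e^{-i\theta}k_3 .
\end{gathered}
\end{equation}
The imaginary parts determine $\alpha'$, $\beta'$ and $\theta'$. To describe the
real parts, define
\begin{align*}
 T_1&=\sin\theta\,\frac{c(1+\eps\beta)}{2a^2}-\cos\theta\,\frac{\eps\ell}{2a^2},\\
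 T_2&=\sin\theta\,\frac{c(\beta-\alpha^2(1+\eps\beta))}{2b^2}
      -\cos\theta\,\frac{\ell(1-\eps\alpha^2)}{2b^2},\\
 T_3&=\sin\theta\,\frac{\alpha a(1-\sigma\beta)}{b\ell}
      +\cos\theta\,\frac{\sigma\alpha a}{bc},\\
 T_4&=\sin\theta\,\frac{\eps\alpha\ell}{ab}
      +\cos\theta\,\frac{\alpha c(1+\eps\beta)}{ab},\\
 T_5&=\sin\theta\,\frac\sigma c-\cos\theta\,\frac{1-\sigma\beta}{\ell}.
\end{align*}
The first and third equations of \eqref{eq:cx} give
\[
 2(\hat a+\hat b)+\hat c+\hat\ell=T_1+\dots+T_5,\qquad
 \hat a-\hat b=T_1-T_2-T_3 .
\]
The two equations \eqref{eq:evo2} are
\[
 \hat a+\hat b=T_1+T_2+T_4,\qquad \hat a+\hat b+\hat c+\hat\ell=T_3+T_5 .
\]
Their sum is the first equation of the preceding line. So the eight equations
are consistent, and they determine all seven derivatives. Using the second
equation of \eqref{eq:cx} as well, we obtain
\begin{equation}\label{eq:ode}
\begin{gathered}
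 \hat a=T_1+\tfrac12(T_4-T_3),\qquad \hat b=T_2+\tfrac12(T_3+T_4),\\
 \hat a+\hat c=T_3+T_5-\hat b-\hat\ell,\\
 \begin{aligned}
 \hat\ell={}&\sin\theta\Bigl(\frac{\alpha a(1-\sigma\beta)}{b\ell}
                 -\frac{\eps\alpha\ell}{ab}\Bigr)\\
 &+\cos\theta\Bigl(\frac{\eps\ell}{2a^2}+\frac{\ell(1-\eps\alpha^2)}{2b^2}
                 -\frac{1-\sigma\beta}{\ell}\Bigr).
 \end{aligned}
\end{gathered}
\end{equation}

\begin{proposition}
The equations \eqref{eq:evo} define a smooth vector field $\XX$ on $\PP$,
independent of $\eps$ and tangent to $\CC$. Each integral curve of $\XX$ in
$\CC$, defined on an interval $I$, gives a weak holonomy $\Gt$-structure on
$I\times G$.\qed
\end{proposition}

\section{Solving the Equations near a Special Orbit}\label{sec:end}

We look for solutions along which $c\to0$, $\theta\to\pi/2$ and $a\to\delta$,
for some $\delta\geqslant0$. The case $\delta=0$ will give a special orbit of
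dimension three, and $\delta>0$ one of dimension five. Our aim is to treat the
two cases together.

Put $s=ac$ and $\varrho=c/a=s/a^2$, and substitute
\[
 \cos\theta=c\gamma,\qquad \sin\theta=(1-c^2\gamma^2)^{1/2},\qquad
 \alpha=\varrho\tilde\alpha,\qquad \eps=a^2\tilde\eps .
\]
Note that $c^2=a^2\varrho^2$. We write $\E$ for any function of
\[
 (b,\ell,\tilde\alpha,\beta,\gamma,\varrho^2,\tilde\eps;\,a^2)
\]
with the following property: on each compact set of complex values of the first
seven variables, with $b\ell\ne0$, it is holomorphic once $|a^2|$ is small
enough. Different occurrences of $\E$ may denote different functions.

Each of $T_2$, $T_3$, $T_4$ and $\hat\ell$ has the form $c\E$. For instance,
$\eps\alpha/a=c\tilde\eps\tilde\alpha$ and
$\cos\theta\,\alpha a/c=c\gamma\tilde\alpha$. Also $T_1=c/(2a^2)+c\E$ and
$T_5=\sigma/c+c\E$. Hence \eqref{eq:ode} gives
\begin{equation}\label{eq:sprime}
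 s'=a(\sigma+c^2\E)=a(1+a^2\E),
\end{equation}
and we may use $s$ as the independent variable. We find
\begin{equation}\label{eq:first}
 \frac{d(a^4)}{ds}=2s(1+a^2\E),\qquad \frac{db}{ds}=\varrho\E,\qquad
 \frac{d\ell}{ds}=\varrho\E .
\end{equation}

For the other three unknowns we use the coefficients of $\Omega$. Since
$u_2=-c\tilde\alpha+ib$, we have $\re P=s^2\gamma$, $\re B=c^2\xi$ and
$\re D=s\eta$, where
\begin{align*}
 \xi&=2b\tilde\alpha\sin\theta+\gamma(c^2\tilde\alpha^2-b^2),\\
 \eta&=(\tilde\alpha\ell+b\beta)\sin\theta+\gamma(c^2\tilde\alpha\beta-b\ell).
\end{align*}
At $c^2=0$ these relations are an invertible affine system for
$(\tilde\alpha,\beta)$. By the implicit function theorem we may therefore replace
$(\tilde\alpha,\beta)$ by $(\xi,\eta)$ among the arguments of $\E$. The imaginary
parts are
\[
 \im P=a^2c\sin\theta,\qquad \im B=c(-b^2+c^2\E),\qquad
 \im D=a(-b\ell+c^2\E).
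\]
So \eqref{eq:evo1} gives
\begin{equation}\label{eq:second}
\begin{aligned}
 \frac{d(s^2\gamma)}{ds}&=-s(\lambda+\tilde\eps\ell+a^2\E),\\
 \frac{d(c^2\xi)}{ds}&=\varrho(\ell+\lambda b^2+a^2\E),\\
 \frac{d(s\eta)}{ds}&=b+\lambda b\ell+a^2\E .
\end{aligned}
\end{equation}
The functions $s,a,b,\ell,\gamma,\xi,\eta$ are local coordinates on $\PP$. Thus
solutions of \eqref{eq:first} and \eqref{eq:second} are the same as integral
curves of $\XX$, with $t$ recovered from \eqref{eq:sprime}.

Choose real parameters with
\begin{equation}\label{eq:par}
 0\leqslant\delta^2\leqslant s_0,\qquad
 |b_0-b_*|\leqslant\tfrac14b_*,\qquad |\ell_0-b_*|\leqslant\tfrac14b_*,
\end{equation}
where $s_0>0$ is to be fixed, and take
\begin{equation}\label{eq:eps}
 \eps=-\delta^2\Bigl(\frac1{b_0^2}+\frac{\lambda}{\ell_0}\Bigr).
\end{equation}
Write $a^4=\delta^4+s^2N$. We integrate the equations from $s=0$ and obtain the
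following system for $U=(N,b,\ell,\gamma,\xi,\eta)$:
\begin{equation}\label{eq:int}
\begin{aligned}
 N(s)&=1+2\int_0^1\tau\,(a^2\E)(\tau s)\,d\tau,\\
 b(s)&=b_0+\int_0^s\varrho\E,\qquad\qquad \ell(s)=\ell_0+\int_0^s\varrho\E,\\
 \gamma(s)&=-\int_0^1\tau\,(\lambda+\tilde\eps\ell+a^2\E)(\tau s)\,d\tau,\\
 \xi(s)&=\int_0^1\frac{\tau a(s)^2}{a(\tau s)^2}\,
        (\ell+\lambda b^2+a^2\E)(\tau s)\,d\tau,\\
 \eta(s)&=\int_0^1(b+\lambda b\ell+a^2\E)(\tau s)\,d\tau .
\end{aligned}
\end{equation}

Let $\mathcal B\subset\mathbb C^6$ be the polydisc
\[
 |N-1|\leqslant\tfrac18,\qquad |b-b_*|,\,|\ell-b_*|\leqslant\tfrac12b_*,\qquad
 |\gamma|,\,|\xi|,\,|\eta|\leqslant L .
\]
Consider the complete metric space of real continuous maps
$(0,s_0]\to\mathcal B$, with the supremum norm. For such a map,
\begin{equation}\label{eq:bounds}
 |a^2|\leqslant2s_0,\quad |\varrho|\leqslant2,\quad
 \Bigl|\frac{\delta^2}{a^2}\Bigr|\leqslant2,\quad
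 \Bigl|\frac{\tau a(s)^2}{a(\tau s)^2}\Bigr|\leqslant2,\quad
 \Bigl|\frac{\partial\log a^2}{\partial N}\Bigr|\leqslant1 .
\end{equation}
The third bound and \eqref{eq:eps} show that $\tilde\eps$ is bounded. The last
shows that $\varrho$, $\tilde\eps$ and the kernel in the equation for $\xi$ are
Lipschitz in $N$. All of these estimates are uniform in $s$ and $\delta$.

Choose $L$ so that the terms without $\E$ in the last three equations of
\eqref{eq:int} have size at most $L-1$. The terms containing $\E$ are $O(s_0)$.
So for small $s_0$ the right-hand side of \eqref{eq:int} maps our space to
itself.

Given two maps, let $\Delta_1$ be the distance between their first three
components and $\Delta_2$ the distance between their last three. The
corresponding distances between their images are at most
\[
 \Gamma s_0(\Delta_1+\Delta_2)\qquad\text{and}\qquad
 \Gamma\Delta_1+\Gamma s_0\Delta_2,
\]
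with $\Gamma\geqslant1$ independent of small $s_0$ and of the parameters. For
small $s_0$ we thus have a contraction in the distance
$\Delta_1+\Delta_2/(4\Gamma)$. Fix such an $s_0$. There is then a unique
solution $U$, and the same argument gives uniqueness on each shorter interval
$(0,s_1]$.

The solution lies in $\CC$. Indeed, as $s\to0$ we have $c\to0$,
$u_2\to ib_0$ and $u_4\to-\ell_0$. Both sides of the second equation of
\eqref{eq:con2} tend to zero. The first tends to
\[
 -\delta^2\ell_0-\eps b_0^2\ell_0=\lambda\delta^2b_0^2,
\]
which is \eqref{eq:eps}. As the differences of the two sides are constant, they
vanish identically.

Now take a convergent sequence of parameters, allowing $\delta\to0$. The
solutions are uniformly bounded, and by \eqref{eq:first} and \eqref{eq:second}
they are equicontinuous on compact subsets of $(0,s_0]$. Dominated convergence
shows that the limit of any convergent subsequence solves \eqref{eq:int} for the
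limiting parameters. By uniqueness, $U(s)$ is continuous in the parameters for
each $s>0$.

Finally, we consider regularity at $s=0$. Suppose first that $\delta=0$. Then
$a^2=sN^{1/2}$, $\varrho=N^{-1/2}$ and $\tilde\eps=0$. The bounds
\eqref{eq:bounds} hold for complex $s$ with $|s|<s_0$. So the contraction may be
run on maps into $\mathcal B$ that are holomorphic in $(s,b_0,\ell_0)$.

Suppose instead that $\delta>0$. For complex $s$ with $|s|<\delta^2/2$, the
function $a^2=\delta^2(1+s^2N/\delta^4)^{1/2}$ again satisfies
\eqref{eq:bounds}. If $U$ is holomorphic and even, then $a^2$ is even and
$\varrho$ is odd, so the right-hand side of \eqref{eq:int} is even. The
contraction may thus be run on even holomorphic maps. In both cases the fixed
point is real for real arguments, and so it agrees with $U$.

\begin{theorem}\label{thm:end}
For all parameters satisfying \eqref{eq:par}, with $\eps$ given by
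\eqref{eq:eps}, the system \eqref{eq:int} defines an integral curve of $\XX$ in
$\CC$. Its point at $s=s_0$ is continuous in $(\delta,b_0,\ell_0)$, including at
$\delta=0$. If $\delta=0$, then $U$ is analytic in $(s,b_0,\ell_0)$ up to $s=0$,
and $N(0)=1$. If $\delta>0$, then $U$ extends to an even analytic function of
$s$ near $0$.\qed
\end{theorem}

The bracket in \eqref{eq:eps} is positive. We may therefore use a small number
$\eps\leqslant0$ as a parameter in place of $\delta$. We call the resulting
curve the \emph{end} with slope $\eps$ and data $p=(b_0,\ell_0)$.

\section{Topology and Boundary Conditions}\label{sec:top}

Let $\eps=-m/n$, with $m$ and $n$ coprime positive integers. The field
$V=E_3+\eps F_3$ satisfies $e_3(V)=1$ and $h(V)=0$. It generates the circle
\[
 S_\eps=\{(z^n,z^{-m}):|z|=1\}\subset T .
\]
The group $K_\eps=S_\eps\cap\ker\chi$ is cyclic of order $2(m+n)$. Let $K$ be any
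finite group with $K_\eps\subset K\subset\ker\chi$. Then $H=S_\eps K$ acts on
$\mathbb C$ through $\chi$, with kernel $K$. So $G\times_H\mathbb C$ is a smooth
manifold with principal orbit $G/K$ and a special orbit of codimension two. The
following boundary conditions are proved in \S\ref{sec:smooth}.

\begin{proposition}\label{prop:smooth}
\textup{(i)} An end with rational slope $\eps<0$ defines a smooth
$\Gt$-structure near the zero section of $G\times_H\mathbb C$.

\textup{(ii)} An end with slope $0$ defines a smooth $\Gt$-structure near
$\{0\}\times\SU(2)$ in $\mathbb H\times\SU(2)$, where $(s,g_1,g_2)$ is
identified with $(s^{1/2}g_1,g_2)$. It depends smoothly on $p$, and the metric on
the special orbit is $b_0^2(f_1^2+f_2^2)+\ell_0^2f_3^2$.
\end{proposition}

Now take rational numbers $\eps_0=-m/n<0$ and $\eps_1\leqslant0$. Put
$K_0=K_{\eps_0}$. Put $K_1=\iota(K_{\eps_1})$ if $\eps_1<0$, and $K_1=\{1\}$ if
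$\eps_1=0$. The principal isotropy group will be $K=K_0K_1$. We define
$M(\eps_0,\eps_1)$ by joining two disc bundles along $G/K$. The first lies in
$G\times_{H_0}\mathbb C$, where $H_0=S_{\eps_0}K$.

If $\eps_1<0$, the second lies in $G\times_{H_1}\mathbb C$, where
$H_1=\iota(S_{\eps_1})K$. If $\eps_1=0$, it lies in
$(\SU(2)\times\mathbb H)/K$, with $K$ acting by right multiplication. This action
is free exactly when $n$ is prime to $2(m+n)$, that is, when $n$ is odd. We call
$(\eps_0,\eps_1)$ \emph{admissible} if either $\eps_1<0$, or $\eps_1=0$ and $n$
is odd.

The fundamental group of $G/K$ is $K$, and those of the two disc bundles are
$K/K_0$ and $K/K_1$. By van Kampen's theorem, $M(\eps_0,\eps_1)$ is
simply-connected. Right multiplication by the diagonal circle extends over both
disc bundles, so $G\times\Un(1)$ acts almost effectively.

When $\eps_1=0$, the manifold is the quotient of $\SU(2)\times S^5$, with
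$S^5\subset\mathbb C\oplus\mathbb H$, by the free circle action
\[
 (g,x,q)\longmapsto(gz^n,\,z^{-2(m+n)}x,\,qz^{-m}).
\]
The sets $q\ne0$ and $x\ne0$ give the two bundles. In the fibration
$S^3\times S^5\to M\to BS^1$, the generator of $H^3(S^3)$ transgresses to $n^2$
times a generator of $H^4(BS^1)$. Hence $H^2(M)=\mathbb Z$ and
$H^4(M)=\mathbb Z/n^2$. Also $\pi_4(M)=\pi_4(S^3\times S^5)=\mathbb Z/2$.

When $\eps_1<0$, both special isotropy groups lie in $T$. So $M$ fibres over
$G/T=S^2\times S^2$, and the fibre is a union of two solid tori. For
$\eps_0\eps_1\ne1$ their meridians are independent. The fibre is then a lens
space, and $b_2(M)=2$.

\begin{proposition}\label{prop:top}
For admissible $(\eps_0,\eps_1)$ with $\eps_0\eps_1\ne1$, the manifold
$M(\eps_0,\eps_1)$ is compact and simply-connected, and it is as described in
Table~\ref{tab}.\qed
\end{proposition}

\begin{table}[ht]
\begin{tabular}{@{}lcccl@{}}
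\toprule
 &$M^7$&Special orbits&$b_2$&Other invariants\\
 & &(dimensions)& & \\
\midrule
$\eps_1=0$&$(S^3\times S^5)/S^1$&$5,\ 3$&$1$&
   $H^4=\mathbb Z/n^2$, $\pi_4=\mathbb Z/2$\\
$\eps_1<0$&lens space bundle&$5,\ 5$&$2$&\\
 &over $S^2\times S^2$&&&\\
\bottomrule
\end{tabular}
\medskip
\caption{The manifolds $M(\eps_0,\eps_1)$, where $\eps_0=-m/n$.}\label{tab}
\end{table}

\section{Solutions: The Squashed Sphere}

Write the points of $S^7\subset\mathbb H^2$ as $(g_1\sin r,g_2\cos r)$, with
$0\leqslant r\leqslant\pi/2$. Taking $\eps=0$, define a curve $o(r)$ in $\PP$ by
\begin{gather*}
 u_1=\tfrac12\sin r\,\bigl(\cos r+\tfrac i{\sqrt5}\sin r\bigr),\qquad
 u_2=\tfrac12\cos r\,\bigl(-\sin r+\tfrac i{\sqrt5}\cos r\bigr),\\
 u_3=iu_1,\qquad u_4=iu_2 .
\end{gather*}
Substitution shows that \eqref{eq:con2} and \eqref{eq:evo1} hold with $t=r$. We
also have $j(o(r))=o(\pi/2-r)$. The metric is
\[
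 dr^2+\tfrac14\sin^2r\cos^2r\sum_i(e_i-f_i)^2
     +\tfrac1{20}\sum_i(\sin^2r\,e_i+\cos^2r\,f_i)^2 .
\]
This is the round metric with the Hopf fibres scaled by $1/\sqrt5$, so $o$
describes $\phi_*$.

Along this curve $a=c$, so $N=1$. The function
$s=\frac14\sin^2r\,(\cos^2r+\frac15\sin^2r)$ is a smooth function of $\sin^2r$
with non-zero derivative at $r=0$. As $r\to0$ we have
\[
 b,\ell\to b_*,\qquad \tilde\alpha,\beta\to\tfrac45,\qquad
 \gamma\to-\tfrac12\lambda,
\]
and so $\xi,\eta\to b_*+\lambda b_*^2$. Near $s=0$ the curve is thus a solution
of \eqref{eq:int} with values in $\mathcal B$. By uniqueness it is the end with
slope $0$ and data $p_*=(b_*,b_*)$. We may assume that $s=s_0$ is reached before
$r=\pi/4$.

The field $\XX$ does not vanish at $o(\pi/4)$, since $\im P\ne0$ there. Choose a
four-dimensional disc $\Sigma\subset\CC$ through this point and transverse to
$\XX$. Identify it with a ball in $\mathbb R^4$.

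For $(\eps,p)$ near $(0,p_*)$, continue the corresponding end along $\XX$. It
stays close to $o$ and meets $\Sigma$ at a point $R_0(\eps,p)$. In the same way,
its image under $j$ meets $\Sigma$ at a point $R_1(\eps,p)$. Put
\[
 F_{\eps_0,\eps_1}(p_0,p_1)=R_0(\eps_0,p_0)-R_1(\eps_1,p_1)\in\mathbb R^4 .
\]
By Theorem~\ref{thm:end}, this is continuous in all of its variables. The map
$F_{0,0}$ is smooth and vanishes at $(p_*,p_*)$.

Suppose that $(\dot p_0,\dot p_1)$ lies in the kernel of the derivative of
$F_{0,0}$ at this zero. Consider the end with slope $0$ and data
$p_*+\tau\dot p_0$, continued a little beyond $\Sigma$. Parameterise it by $r$,
smoothly in $\tau$, so that three conditions hold:
\begin{itemize}
\item for $\tau=0$ we recover $o(r)$;
\item near $r=0$ the function $s(r)$ is independent of $\tau$;
\item near $r=\pi/4$ the flow time from $\Sigma$ is $r-\pi/4$.
\end{itemize}
By Proposition~\ref{prop:smooth}(ii), this gives a smooth family of weak holonomy
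structures through $\phi_*$ on a neighbourhood of $\{r\leqslant\pi/4\}$ in $S^7$.
Using $\dot p_1$ and $j$, we get a second family on a neighbourhood of
$\{r\geqslant\pi/4\}$.

Near $r=\pi/4$ the two families are determined in the same way by $R_0$ and
$R_1$. Their derivatives at $\tau=0$ therefore agree, and they define a
$G$-invariant three-form $\dot\phi$ on $S^7$. Proposition~\ref{prop:rigid} gives
$\dot\phi=L_X\phi_*$, and by averaging we may take $X$ to be $G$-invariant.

The isotropy group of a point on a special orbit fixes no non-zero normal
vector. So $X$ is tangent to each special orbit, and it restricts to a
left-invariant field on $\SU(2)$. Such a field is Killing for the round metric
that $\phi_*$ induces there. Hence $\dot\phi$ does not change the metrics on the
two special orbits to first order. The formula for these metrics in
Proposition~\ref{prop:smooth}(ii) now gives $\dot p_0=\dot p_1=0$.

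\begin{proposition}\label{prop:trans}
The point $(p_*,p_*)$ is a non-degenerate zero of $F_{0,0}$.\qed
\end{proposition}

\section{Solutions: The New Examples}

Choose a closed ball about $(p_*,p_*)$ on which $F_{0,0}$ is a diffeomorphism
onto its image. For small $\eps_0,\eps_1\leqslant0$, the map $F_{\eps_0,\eps_1}$
is uniformly close to $F_{0,0}$ on this ball. It therefore has degree $\pm1$ over
the origin, and so it has a zero. These zeros tend to $(p_*,p_*)$ as
$(\eps_0,\eps_1)\to0$.

At a zero, the two ends are parts of one integral curve of $\XX$ in $\CC$. The
corresponding three-form is invariant under $\ker\chi$, so it descends to the
principal orbits $G/K$. If $(\eps_0,\eps_1)$ is admissible, then
Proposition~\ref{prop:smooth} extends it over both special orbits. We obtain a
smooth $\Gt$-structure $\phi$ on $M=M(\eps_0,\eps_1)$, and
$d\phi=\lambda{*\phi}$ holds everywhere by continuity. Let $W$ be a fixed
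neighbourhood of $\{\pi/4\}\times G$ in $(0,\pi/2)\times G$. The lift of $\phi$
to $W$ converges smoothly to $\phi_*$ as $(\eps_0,\eps_1)\to0$.

We next show that $\phi$ is proper. The cone over $\phi_*$ is real-analytic and
has holonomy $\Spin(7)$. So at any point its curvature and finitely many
covariant derivatives of the curvature span a space of endomorphisms of
dimension $21$ \cite[Chapter~II]{KN}. For small $(\eps_0,\eps_1)$, the
corresponding span for the cone over $\phi$ has dimension at least $21$. It lies
in the holonomy algebra, so the holonomy is $\Spin(7)$.

Let $\widehat G$ be the identity component of the isometry group of $M$. It
preserves $\phi$, because $\phi$ is proper. The sphere and the Berger space have
$b_2=0$, while the Aloff--Wallach spaces have $b_2=1$ and
$\pi_4=\pi_4(\SU(3))=0$. Comparison with Table~\ref{tab} shows that $\widehat G$
is not transitive. It therefore has the same orbits as $G$.

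By the classification of principal orbits in \cite[Theorem~3.1]{CS}, a group
acting on a $\Gt$-manifold with principal orbits finitely covered by
$S^3\times S^3$ has Lie algebra $2\su(2)$, $2\su(2)\oplus\un(1)$ or $3\su(2)$. In
the last case the principal isotropy algebra is the diagonal $\su(2)$. This lies
in no subalgebra of dimension four, so there could be no orbit of dimension
five. Since $G\times\Un(1)$ acts on $M$, the isometry algebra is
$2\su(2)\oplus\un(1)$.

If $\phi$ were squashed, its Reeb fields would span a copy of $\su(2)$, and this
would have to lie in $2\su(2)$. For $\phi_*$, the Killing field given by
$(Y_1,Y_2)\in2\su(2)$ has squared length
\[
 |u_1|^2|Y_1|^2+|u_2|^2|Y_2|^2
 -\tfrac25\sin^2r\cos^2r\,
   \langle\Ad_{g_1}^{-1}Y_1,\Ad_{g_2}^{-1}Y_2\rangle .
\]
This varies along the orbits if $Y_1$ and $Y_2$ are both non-zero, and it varies
with $r$ if exactly one is non-zero. So no non-zero element of $2\su(2)$ has
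constant length on $W$. By compactness of the unit sphere in $2\su(2)$, the same
is true for all nearby metrics. Thus $\phi$ is not squashed.

Finally, the volume density along an end is $a^2b^2c\ell\,dt$, which is a bounded
multiple of $ds$. The volume of $M$ is therefore at most a constant times
$1/|K|\leqslant1/(2(m+n))$. Since $\lambda$ is fixed and these volumes tend to
zero with $\eps_0$, each row of Table~\ref{tab} contains infinitely many
homothety classes.

\begin{theorem}\label{thm:main}
There is an $\eps_*>0$ with the following property. Let
$\eps_0\in(-\eps_*,0)$ and $\eps_1\in(-\eps_*,0]$ be rational, and suppose that
the denominator of $\eps_0$ is odd if $\eps_1=0$. Then the compact,
simply-connected manifold $M(\eps_0,\eps_1)$ carries a weak holonomy
$\Gt$-structure whose cone has holonomy $\Spin(7)$. Its isometry algebra is
$2\su(2)\oplus\un(1)$ and acts with cohomogeneity one. The structure is neither
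homogeneous nor obtained by squashing a 3-Sasakian metric.

The examples with $\eps_1=0$ have $b_2=1$ and realise infinitely many homotopy
types. Those with $\eps_1<0$ have $b_2=2$ and include infinitely many pairwise
non-homothetic metrics.\qed
\end{theorem}

\begin{remark}
At $p_*$, equation \eqref{eq:eps} reads $\eps=-44\delta^2$. Without the error
terms, \eqref{eq:sprime} and \eqref{eq:first} give $a^4=\delta^4+s^2$, which
describes the Eguchi--Hanson metric. So the slope of the collapsing circle is
proportional to the area of the exceptional sphere, and in particular it cannot
be zero when $\delta>0$.
\end{remark}

\begin{remark}
The argument gives no explicit value for $\eps_*$, and we do not claim that the
structures are unique. It would be interesting to know how far the family can be
continued.
\end{remark}

\section{Smoothness of the Three-form}\label{sec:smooth}

It remains to prove Proposition~\ref{prop:smooth}. Write $t_s=dt/ds$. Along an
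end we have
\begin{equation}\label{eq:phi}
\begin{split}
 \phi={}&t_s\,ds\,(w_1\mu+w_2e_3h)
   +e_3(\re P\,e_{12}+\re B\,f_{12}+\re C\,\kappa)\\
   &+h(\re A\,e_{12}+\re Q\,f_{12}+\re D\,\kappa).
\end{split}
\end{equation}
The formulas of \S\ref{sec:orbit} and \S\ref{sec:end} give
\begin{equation}\label{eq:coef}
\begin{gathered}
 t_sw_1=\frac{b}{\sigma+c^2\E},\qquad t_sw_2=\frac{\varrho\ell}{\sigma+c^2\E},\\
 \re P=s^2\gamma,\qquad \re B=c^2\xi,\qquad \re D=s\eta,\qquad \re Q=\E,\\
 \re C=-s(b\sin\theta+c^2\tilde\alpha\gamma),\qquad
 \re A=-a^2(\ell\sin\theta+c^2\beta\gamma).
\end{gathered}
\end{equation}

Suppose first that $\delta>0$. By Theorem~\ref{thm:end}, the functions $a$, $U$
and $\E$ are even in $s$, while $c$ and $\varrho$ are odd. Let
$x=se^{i\vartheta}$ be the coordinate on $\mathbb C$. We pull $\phi$ back to
$G\times(\mathbb C\setminus\{0\})$ by the map
\[
 (g,x)\longmapsto\bigl(s,\,g\exp(\vartheta V/\sigma)K\bigr),
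\]
which is the quotient by $H$. This replaces $e_3$ by $e_3+d\vartheta/\sigma$ and
$\Lambda=\mu+i\kappa$ by $e^{i\vartheta}\Lambda$. It leaves $h$, $e_{12}$ and
$f_{12}$ unchanged.

Even smooth functions of $s$ are smooth on $\mathbb C$, and so are the forms
$s\,ds$, $s^2d\vartheta$ and $s\,ds\,d\vartheta$. The same holds for $x\Lambda$
on $G\times\mathbb C$. By \eqref{eq:coef}, this accounts for every term of
\eqref{eq:phi} except
\[
 \psi_1\,ds\,\re(e^{i\vartheta}\Lambda)
 -\psi_2\,s\,d\vartheta\,\im(e^{i\vartheta}\Lambda),
\]
where $\psi_1=t_sw_1$ and $\psi_2=-\re C/(\sigma s)$. Both functions are even,
and both equal $b_0/\sigma$ at $s=0$. The expression is equal to
\[
 \psi_2\re(dx\wedge\Lambda)+\frac{\psi_1-\psi_2}{s^2}\,s\,ds\wedge\re(x\Lambda),
\]
which is smooth. Hence $\phi$ extends smoothly to $G\times_H\mathbb C$.

As $s\to0$, the metric is asymptotic to
\[
 \frac{ds^2+s^2d\vartheta^2}{\sigma^2\delta^2}
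 +\delta^2(e_1^2+e_2^2)+b_0^2(f_1^2+f_2^2)+\ell_0^2h^2 .
\]
So the adapted coframes are bounded, with bounded inverses, relative to a smooth
metric on the bundle. Passing to limits of these coframes shows that $\phi$ is a
$\Gt$-structure along the zero section too. This proves (i).

Now let $\delta=0$, so that $\sigma=1$ and $h=f_3$. The functions $U$ and
$\varrho$ are analytic in $s$, and $a^2$ and $c^2$ are analytic multiples of $s$.
For $q=s^{1/2}g_1\in\mathbb H$ we have $s=|q|^2$, and the $se_i$ are the
components of $2\im(\bar q\,dq)$. These are smooth, and so are the forms
$d(se_i)=ds\,e_i-se_{jk}$ and $s^2e_{123}=-se_3\wedge d(se_3)$. By
\eqref{eq:coef}, the terms of \eqref{eq:phi} involving $P$, $B$, $D$ and $Q$ are
smooth.

The remaining terms have the form $f_i\wedge(\psi_1\,ds\,e_i-s\psi_2e_{jk})$,
with $\psi_1$ and $\psi_2$ analytic in $s$. For $i=1,2$ we have $\psi_1=t_sw_1$
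and $\psi_2=-\re C/s$, and both equal $b_0$ at $s=0$. For $i=3$ we have
$\psi_1=t_sw_2$ and $\psi_2=-\re A/s$, and both equal $\ell_0$ at $s=0$ because
$N(0)=1$. In each case
\[
 \psi_1\,ds\,e_i-s\psi_2e_{jk}
 =\psi_2\,d(se_i)+\frac{\psi_1-\psi_2}{s}\,ds\wedge se_i
\]
is smooth. All coefficients are analytic in $(b_0,\ell_0)$ as well.

As $s\to0$, the metric is asymptotic to
\[
 \frac{ds^2}{s}+s\sum_ie_i^2+b_0^2(f_1^2+f_2^2)+\ell_0^2f_3^2,
\]
and the first two terms are $4|dq|^2$. As before, the extension is a
$\Gt$-structure, and it induces the stated metric on the special orbit. This
proves (ii).\qed

\end{document}
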